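# Hall viscosity of the Read–Rezayi states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Read predicted that the Hall viscosity of the Read–Rezayi state with parameters $(k,p)$ equals $\frac14(p+2)\hbar\bar n$, where $\bar n$ is the particle density. His derivation rests on a screening hypothesis. We prove the formula without this hypothesis, for all $k\geq1$ and $p\geq0$, in the following sense. The Berry flux of the torus states through an arbitrary disc in the upper half-plane, per particle and per state, tends to $(p+2)/4$ times the hyperbolic area of the disc. The case $k=2$, $p=1$ is the Moore–Read state at filling $1/2$. We also show that the free energy of these states has a thermodynamic limit. The main tool is an estimate which reduces a Fock space vector of energy $E$ to a ground state by adding $o(E)$ particles.

## 1. Introduction

Avron, Seiler and Zograf [ASZ] showed that a quantum Hall fluid has a non-dissipative viscosity $\eta_H$. It is given by the Berry curvature of the ground states on a torus, regarded as functions of the modular parameter $\tau=\tau_1+i\tau_2$. They computed it for a filled Landau level.

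Read [R] proposed a formula for the fractional states built from conformal blocks. Among these are the Laughlin states and the non-Abelian states of Moore and Read [MR] and of Read and Rezayi [RR1]. They form one family, labelled by integers $k\geq1$ and $p\geq0$, with filling factor $k/(kp+2)$. The formula is $\eta_H=\frac14(p+2)\hbar\bar n$. Equivalently, for $N$ particles the curvature per state is, to leading order,
$$
N\,\frac{p+2}{4}\,\frac{d\tau_1\,d\tau_2}{\tau_2^{2}} .\tag{1.1}
$$

The argument of [R] assumes that a certain perturbed conformal field theory is massive. The formula was tested numerically in [RR2], and its version for the cylinder in [ZMP], [PH].

For the Laughlin states the norm of the wave function is a Coulomb gas partition function. The formula was derived from this analogy in [R], [TV], and rigorous expansions of the Coulomb free energy to order $N$ are known [LS], [BBNY]. For the Moore–Read state there is a plasma description [BGN], in which screening is again an input. Other rigorous work concerns Laughlin states on cylinders of fixed circumference [JLS], [SW], and Chern classes of bundles of Laughlin states [KZ]. A Chern class does not determine how the curvature is distributed. We know of no earlier proof of (1.1) for a non-Abelian state.

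In this article we prove (1.1) for all $k$ and $p$, with a power saving in the error (Theorem 6). The result holds for the full space of torus states and for each state separately. We assume neither screening nor a spectral gap. The convergence is that of measures on the upper half-plane, so it determines the leading term of the Berry phase around every fixed loop. We do not claim convergence of the curvature at individual points.

The proof uses the description of these states by modes of vertex operators [ZM], [EPRB]. On a cylinder the norm is supermultiplicative under cutting. This is the known product rule [JLS], [BR]. Our main step is the opposite inequality, up to a factor $e^{o(N)}$ (Proposition 3).

To obtain it we show that a vector of energy $E$ crossing the cut can be reduced to a ground state by $o(E)$ operators, with a loss $e^{o(E)}$ (Proposition 1). Without control of norms, statements of this kind go back to the semi-infinite construction of Feigin and Stoyanovsky [FS] and the spanning sets of Gaberdiel and Neitzke [GN].

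Once the free energy is known to be local, it can be read off from the round sphere, where symmetry fixes the density (Theorem 4). The torus is then cut open into a cylinder.

## 2. Definition of the Read–Rezayi states

### 2.1

Fix $k\geq1$ and $p\geq0$, and put $q=p+2/k$, $h=(p+2)/2$. Throughout, $N$ is a large multiple of $k$. The letter $C$ denotes positive constants depending only on $k$, $p$ and, where one is present, a fixed parameter $A>1$. The indicator of a condition is written $[\,\cdot\,]$. For a finite sequence $\lambda$ we put $|\lambda|=\sum\lambda_i$ and $\|\lambda\|^2=\sum\lambda_i^2$.

Let $\mathfrak h$ be the Euclidean space with basis $\beta_1,\dots,\beta_k$ and $(\beta_r,\beta_{r'})=p+2\delta_{rr'}$. Put $\beta=\frac1k\sum\beta_r$, so that $(\beta,\beta)=(\beta,\beta_r)=q$.

For a subspace $\mathfrak a\subset\mathfrak h$ let $S(\mathfrak a)$ be the graded Fock space of the operators $\alpha(t)$, $\alpha\in\mathfrak a$, $t\neq0$. They satisfy $[\alpha(t),\alpha'(t')]=t(\alpha,\alpha')\delta_{t+t',0}$ and $\alpha(t)^*=\alpha(-t)$. Set
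$$
\Gamma_\alpha(x)=\exp\Big(\sum_{t>0}\frac{\alpha(-t)}t x^t\Big)\exp\Big(-\sum_{t>0}\frac{\alpha(t)}t x^{-t}\Big).
$$

A *sector* is a pair $\sigma=(\ell,s)$ of integers with $0\leq\ell\leq k$. Define $\mu\in\mathfrak h$ by $(\mu,\beta_r)=s-h+[r\leq\ell]$, and let
$$
\mathcal F=\bigoplus_{\xi=\mu+\sum n_r\beta_r}S(\mathfrak h)\otimes e^\xi\qquad(n_r\in\mathbb Z),
$$
where the $e^\xi$ are orthonormal. The part with $\sum n_r=n$ is denoted $\mathcal F_n$. The operator $L_0$ is the degree plus $\frac12(\xi,\xi)$, and $\alpha(0)$ acts by $(\alpha,\xi)$. The electron operator is
$$
V(x)=\sum_{r=1}^k e^{\beta_r}x^{\beta_r(0)+h}\,\Gamma_{\beta_r}(x)=\sum_{l\in\mathbb Z}V_l\,x^l .
$$
The mode $V_l$ raises $L_0$ by $l$, and $V_lV_{l'}=(-1)^pV_{l'}V_l$. We write $V_\lambda=V_{\lambda_n}\cdots V_{\lambda_1}$. Normal ordering gives
$$
\sum_\lambda x^\lambda V_\lambda e^\mu=\sum_{\chi}\prod_i x_i^{s+[\chi_i\leq\ell]}\prod_{i<j}(x_j-x_i)^{p+2[\chi_i=\chi_j]}\exp\Big(\sum_{i,t}\frac{\beta_{\chi_i}(-t)}tx_i^t\Big)e^{\mu+\sum\beta_{\chi_i}},\tag{2.1}
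$$
where $\chi$ runs over $\{1,\dots,k\}^n$.

For $k\mid n$ let $\Psi_n^\sigma(x)$ be the coefficient of $1\otimes e^{\mu+n\beta}$ in (2.1). It is a sum over those $\chi$ which take each value $n/k$ times. For $\sigma=(0,0)$ it is the Read–Rezayi polynomial in the form of [CGT]. Changing $s$ only shifts the indices of the modes.

### 2.2

In $\mathcal F_n$, raising $n_r$ by one raises $\frac12(\xi,\xi)$ by $s+pn+2n_r+[r\leq\ell]$. Therefore the minimum of $L_0$ on $\mathcal F_i$ exceeds the minimum on $\mathcal F_{i-1}$ by $\rho_i$, where
$$
\rho_i=s+p(i-1)+[i>k-\ell]\quad(1\leq i\leq k),\qquad\rho_{i+k}=\rho_i+kq .
$$
We call $\rho$ the *root sequence* of the sector, and put $\rho_{(a,b]}=(\rho_{a+1},\dots,\rho_b)$. The root sequence is non-decreasing, and $\rho_i<\rho_{i+1}$ when $k\mid i$.

The *energy* $H$ on $\mathcal F_n$ is $L_0$ minus its minimum. It takes values in $\mathbb Z_{\geq0}$. For an operator $X$ we denote by $X[t]$ the component which lowers the energy by $t$.

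For $1\leq j\leq k$ put
$$
Y_j=\sum_{I\subset\{1,\dots,k\},\ |I|=j}e^{\beta_I}\,\Gamma_{\beta_I}(1),\qquad \beta_I=\sum_{r\in I}\beta_r .
$$
The product $V(x_j)\cdots V(x_1)$ is divisible by $\prod_{i<i'}(x_{i'}-x_i)^p$, and the quotient equals $j!\,Y_j$ at $x=(1,\dots,1)$. Taking the corresponding Taylor coefficient we get
$$
Y_j=\frac1{j!}\sum_{\pi\in\mathbb Z^j}\ \prod_{i=1}^j\binom{\pi_i}{p(i-1)}V_\pi .\tag{2.2}
$$
On vectors of energy $E$ in $\mathcal F_n$, the component $Y_j[t]$ involves only the $\pi$ with $|\pi|=|\rho_{(n,n+j]}|-t$ and all $\pi_i\geq\rho_{n+1}-E$.

Put $B_t=\beta(t)/\sqrt q$. Then
$$
[B_t,B_{t'}]=t\delta_{t+t',0},\qquad[B_t,V_l]=\sqrt q\,V_{l-t},\qquad[B_t,Y_j[t']]=j\sqrt q\,Y_j[t+t'].\tag{2.3}
$$

### 2.3

Let $\bar\xi$ be the projection of $\xi$ to $\beta^\perp$. Then $\mathcal F_n=\mathcal B\otimes\mathcal N_n$, where $\mathcal B=S(\mathbb R\beta)$ and $\mathcal N_n=\bigoplus S(\beta^\perp)\otimes e^{\bar\xi}$. The energy is the sum of the degree $H_B$ on $\mathcal B$ and a *neutral energy* on $\mathcal N_n$. Likewise
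$$Y_j=\Gamma_{j\beta}(1)\otimes\psi_j .$$
The $\psi_j$ are the parafermions of [ZF]. We have $\psi_k=1$ and $\psi_j^*=\psi_{k-j}$, with $\psi_0=1$. The spaces $\mathcal N_n$ and the operators $\psi_j$ do not depend on $p$ or $s$, and $\mathcal N_{n+k}=\mathcal N_n$.

Let $\mathcal P=\bigoplus_{n\bmod k}\mathcal P_n$ be the smallest subspace which contains $e^{\bar\mu}$ and is stable under all $\psi_j[t]$. Put $\mathcal H_n=\mathcal B\otimes\mathcal P_n$, and let $\mathcal H_{n,E}$ be its part of energy $E$. We identify $\mathcal H_{n+k}$ with $\mathcal H_n$. The usual bound on the number of partitions gives $\dim\mathcal H_{n,E}\leq e^{C\sqrt{1+E}}$.

The group $\mathfrak S_\ell\times\mathfrak S_{k-\ell}$ fixes every vector of $\mathcal H_n$ and permutes transitively the $e^\xi\in\mathcal F_n$ of energy zero. The mode $V_{\rho_{n+1}}$ maps their sum to a positive multiple of the next such sum. Hence $\mathcal H_{n,0}$ is a line, and $V_{\rho_{n+1}}$ does not vanish on it.

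**Lemma 1.** *For $p=0$ and $s=1$ the space $\bigoplus_{n\in\mathbb Z}\mathcal H_n$ is an irreducible unitary highest weight $\widehat{\mathfrak{sl}}_2$-module of level $k$. The generators $e_i$ and $f_i$ are the components of $Y_1$ and $Y_1^*$ which lower $L_0$ by $i$, and $h_i=k\beta(i)$.*

*Proof.* By the Frenkel–Kac construction [FK], $\mathcal F$ is a tensor product of $k$ unitary modules of level one. The highest weight vector $e^\mu$ generates an irreducible submodule $\mathcal L$, which is contained in the submodule $\bigoplus\mathcal H_n$.

The module $\mathcal L$ is stable under the $B_t$, so $\mathcal L=\bigoplus\mathcal B\otimes\mathcal P'_n$. By (2.2) it is stable under the components of $Y_j$ and $Y_k^*$. Hence $\mathcal P'_{n+k}=\mathcal P'_n$, and $\mathcal P'$ is stable under all $\psi_j[t]$. Thus $\mathcal P'=\mathcal P$. ∎

**Lemma 2.** *The compressions of $Y_j$ and $\psi_j$ to energies at most $E$ have norm at most $(2+E)^C$.*

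*Proof.* Only the modes $\alpha(t)$ with $|t|\leq E$ contribute to the compression of $\Gamma_\alpha(1)$. With these modes alone, $\Gamma_\alpha(1)$ is a unitary Weyl operator multiplied by $\exp\big(\frac12(\alpha,\alpha)\sum_{t\leq E}1/t\big)$. ∎

We shall also use a *reflection symmetry*. The map $-1$ of $\mathfrak h$, followed by a relabelling of the $\beta_r$, is an isometry from the sector $(\ell,s)$ to the sector $(k-\ell,2h-s-1)$. It exchanges $\psi_j$ with $\psi_{k-j}$, so it carries $\mathcal H_{n,E}$ to $\mathcal H_{-n,E}$. It carries $V_l^*$ to $V_{-l}$.

### 2.4

Let $N_\phi=qN$ and $\mathfrak q=e^{2\pi i\tau}$. If $\lambda\in\mathbb Z^N$ satisfies $|\lambda|=|\rho_{(a,a+N]}|$ for some integer $a$, put
$$
\Phi^\sigma_\lambda(\tau)=\sum_{E\geq0}\operatorname{Tr}\big(V_\lambda\,\big|\,\mathcal H_{a,E}\big)\ \mathfrak q^{\,E+(\|\rho_{(a,a+N]}\|^2-\|\lambda\|^2)/2N_\phi}.\tag{2.4}
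$$
Otherwise put $\Phi_\lambda^\sigma=0$. The series converges by Lemma 2.

By cyclicity of the trace, each term of (2.4) is unchanged under
$$
\lambda\mapsto(\lambda_2,\dots,\lambda_N,\lambda_1+N_\phi),\qquad a\mapsto a+1,\qquad E\mapsto E+\lambda_1-\rho_{a+1}.\tag{2.5}
$$
Hence adding $N_\phi$ to an entry of $\lambda$ multiplies $\Phi^\sigma_\lambda$ by $(-1)^{p(N-1)}$.

**Definition.** The Read–Rezayi state of sector $\sigma$ on the torus $\mathbb C/(\mathbb Z+\tau\mathbb Z)$, in the coordinates $z_j=X_j+\tau X'_j$, is
$$
\Psi^\sigma(\tau)=\sum_{\lambda\in\mathbb Z^N}\Phi^\sigma_\lambda(\tau)\prod_{j=1}^N\exp\Big(2\pi i\lambda_jX_j+\frac{\pi i\tau}{N_\phi}(\lambda_j+N_\phi X'_j)^2\Big)\ \in\ L^2([0,1]^{2N}).
$$

These are the genus one conformal blocks of $N$ electron operators, expanded in Landau orbitals. Let $\Sigma$ be a maximal set of sectors whose root sequences are distinct as multisets. It has $(k+1)(kp+2)/2$ elements, which is the degeneracy found in [RR1].

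Put
$$\langle\Phi,\Phi'\rangle=\frac1{N!}\sum_{\lambda\in\{0,\dots,N_\phi-1\}^N}\overline{\Phi_\lambda}\,\Phi'_\lambda .$$
Gaussian integration gives
$$
\langle\Psi^\sigma,\Psi^{\sigma'}\rangle=N!\,(2N_\phi\tau_2)^{-N/2}\langle\Phi^\sigma,\Phi^{\sigma'}\rangle.\tag{2.6}
$$

Let $U\subset\mathbb C^\Sigma$ be a non-zero subspace. An orthonormal basis of $U$ gives linear combinations of the $\Psi^\sigma$, which depend holomorphically on $\tau$. Let $\mathcal G_U(\tau)$ be their Gram matrix. Where it is invertible, the trace of the Berry curvature of their span is, with a suitable orientation,
$$
\omega_U=\tfrac12\,\Delta\log\det\mathcal G_U\ d\tau_1d\tau_2,\qquad \Delta=\partial_{\tau_1}^2+\partial_{\tau_2}^2 .\tag{2.7}
$$
This form is non-negative.

## 3. Reduction to a ground state

### 3.1. The charged and the neutral parts

Let $\Pi_m$ be the projection of $\mathcal B$ onto $\mathbb C[B_{-1},\dots,B_{-m}]$. For $\theta=j\sqrt q$ consider the unitary operator
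$$W=\exp\Big(\theta\sum_{t=1}^m(B_{-t}-B_t)/t\Big).$$
Then
$$
\Pi_m\Gamma_{j\beta}(1)\Pi_m=\varkappa W\Pi_m\quad(\varkappa\geq1),\qquad W^*H_BW=H_B+\theta J+\theta^2m,\tag{3.1}
$$
where $J=\sum_{t=1}^m(B_t+B_{-t})$. The operator $J$ changes $H_B$ by at most $m$. Since $H_B=\sum_{t>0} B_{-t}B_t$, its norm on vectors with $H_B\leq F$ is at most $2\sqrt{m(F+m)}$.

**Lemma 3.** *Let $m$ be large and $F\geq m^5$. If $v=\Pi_mv$ and $H_Bv=Fv$, then*
$$\sum_{t\geq m}\|Y_k[t]v\|^2\geq\|v\|^2/F .$$

*Proof.* Let $\|v\|=1$ and take $j=k$ in (3.1). Let $T$ be the random variable given by the observable $F-H_B$ in the state $Wv$. By (3.1),
$$
\mathbb ET=-\theta^2m,\qquad\mathbb ET^2\geq\theta^2\sum_{t=1}^m\|B_tv\|^2=\theta^2F,\qquad\mathbb ET^4\leq C(mF)^2 .
$$
Hölder's inequality gives
$$\mathbb E|T|\geq(\mathbb ET^2)^{3/2}(\mathbb ET^4)^{-1/2}\geq\frac{\sqrt F}{Cm}.$$
Hence $\mathbb ET_+=\frac12(\mathbb E|T|+\mathbb ET)\geq2m$. As $T\leq F$, it follows that $\mathbb P(T\geq m)\geq m/F$. The first formula of (3.1) and $\psi_k=1$ finish the proof. ∎

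**Lemma 4.** *Let $k\geq2$, let $m$ be large, and let $u\in\mathcal P_n$ have energy $F\geq m^4$. Then*
$$\sum_{t\geq m}\big(\|\psi_1[t]u\|^2+\|\psi_{k-1}[t]u\|^2\big)\geq\|u\|^2 .$$

*Proof.* We may assume that $p=0$, $s=1$, $0\leq n<k$ and $\|u\|=1$. Put $v=1\otimes u$ and use Lemma 1.

Define $c_j$ by $\sum c_jx^j=(1-x)^{-2/k}$. It is the squared norm of the degree $j$ part of $\Gamma_{\pm\beta}(1)1$. These numbers are non-increasing, $c_0=1$, and $c_j\geq2/(kj)$ for $j\geq1$. We have
$$
\|e_iv\|^2+\|f_iv\|^2=\sum_{j\geq0}c_j\,b_{i+j},\qquad b_i=\|\psi_1[i+\epsilon_+]u\|^2+\|\psi_{k-1}[i+\epsilon_-]u\|^2 .
$$
Here $\epsilon_\pm$ are bounded integers which account for the difference between $L_0$ and $H$. Note that $b_i=0$ for $i>F+C$.

Suppose the lemma fails. Then $\sum_{i\geq r}b_i<1$ for $r=2m$. The commutation relations of $\widehat{\mathfrak{sl}}_2$ give
$$
c_{2r}\sum_{i=0}^rb_i\leq\|e_{-r}v\|^2+\|f_{-r}v\|^2=\|e_rv\|^2+\|f_rv\|^2+2kr\leq1+2kr .
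$$
Thus $\sum_{i=0}^rb_i\leq Cr^2$.

Now $h_iv=0$ for $i>0$, the eigenvalue of $h_0$ on $v$ is bounded, and the Sugawara operator differs from $L_0$ by a constant. The Sugawara formula [K, §12.8] therefore gives
$$
(k+2)F-C\leq\sum_{i\geq0}\big(\|e_iv\|^2+\|f_iv\|^2\big)\leq\sum_{i\geq0}(i+1)b_i\leq Cr^3+F .
$$
This contradicts $F\geq m^4$. ∎

### 3.2. Words

We call the operators $B_t$ $(t\geq1)$ and $Y_j[t]$ $(1\leq j\leq k,\ t\in\mathbb Z)$ *letters*, and $t$ the *drop* of the letter. A product of letters is a *word*.

**Lemma 5.** *Let $E$ be large and let $v\in\mathcal H_{n,E}$ be a unit vector. Then $\|Xv\|\geq E^{-C}$ for some letter $X$ with drop at least $E^{1/50}$.*

*Proof.* Put $m=\lceil E^{1/50}\rceil$ and $K=m^5$. Let $\varepsilon$ be the maximum of $\|Xv\|$ over the letters with drop at least $m$. Let $Q$ be the projection onto energies at most $E-m$. By Lemma 2,
$$
\|QY_jv'\|\leq E^C(\varepsilon+\|v-v'\|)\qquad(v'\in\mathcal H_{n,E}).\tag{3.2}
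$$

The vector $v_1=\Pi_mv$ satisfies
$$\|v-v_1\|^2\leq\sum_{t>m}\|B_tv\|^2\leq E\varepsilon^2 .$$
Let $v_2$ be the part of $v_1$ with $H_B\leq K$. The $H_B$-components of $v_1$ have different neutral energies, so their images under $Y_k$ are orthogonal. Lemma 3 gives $\|v_1-v_2\|^2\leq E\|QY_kv_1\|^2$. By (3.2) we get $\|v-v_2\|\leq E^C\varepsilon$.

It remains to prove that $\|v_2\|\leq E^C\varepsilon$. For $k=1$ we have $v_2=0$, so let $k\geq2$. The neutral energies in $v_2$ are at least $E-K\geq(2K^2)^4$. By Lemma 4 there are $j\in\{1,k-1\}$ and $t\geq2K^2$ such that $y=\psi_j[t]v_2$ satisfies
$$\|y\|^2\geq\|v_2\|^2/(2E).$$

Use (3.1) with this $j$ and with $K$ in place of $m$. It shows that $\|H_B^iWy\|\leq C_iK^i\|y\|$ for every $i$. The neutral energy of $y$ is at most $E-t$, so $H_B>K^2$ on $(1-Q)Wy$. Hence
$$
\|(1-Q)Wy\|\leq C_iK^{-i}\|y\|\quad\text{for every }i.
$$

Let $\tilde y$ be the part of $\psi_jv_2$ with neutral energy at most $E$. Then $\langle\tilde y,y\rangle=\|y\|^2$, and $\|\tilde y\|\leq E^C\|y\|$ by Lemma 2. Since $K\geq E^{1/10}$, a large fixed $i$ gives
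$$
|\langle QY_jv_2,Wy\rangle|=\varkappa\,|\langle W\tilde y,QWy\rangle|\geq\|y\|^2-\|\tilde y\|\,\|(1-Q)Wy\|\geq\tfrac12\|y\|^2 .
$$
So $\|y\|\leq2\|QY_jv_2\|\leq E^C\varepsilon$ by (3.2). ∎

**Proposition 1.** *For every $v\in\mathcal H_{n,E}$ there is a word $\mathbf w$ with at most $S=C(1+E)^{49/50}$ letters such that*
$$\|\mathbf wv\|\geq(2+E)^{-CS}\|v\| .$$
*The word maps $\mathcal H_{n,E}$ to some $\mathcal H_{n',0}$ with $k\mid n'$. Its intermediate energies, and the sum of its positive drops, are at most $E+C$.*

*Proof.* After $O(E^{49/50})$ applications of Lemma 5 the energy is below a constant. Up to periodicity in $n$, this leaves finitely many finite-dimensional spaces. So it suffices to find, for each $v\neq0$, a word taking $v$ to a non-zero multiple of $1\otimes e^{\bar\mu}$. Finitely many words then have no common kernel, and compactness gives a uniform bound.

The operators $B_t$ $(t\neq0)$ and $Y_j[t]$ generate from $v$ a space of the form $\mathcal B\otimes\mathcal P'$. Here $\mathcal P'\neq0$ is graded by $n\bmod k$ and is stable under all $\psi_j[t]$. By Lemma 1, $\mathcal P'=\mathcal P$. Hence some product of these operators takes $v$ to a non-zero multiple of $1\otimes e^{\bar\mu}$.

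By (2.3) we can move the $B_t$ with $t<0$ to the left. The terms in which they remain do not contribute at energy zero, and the other terms are words. ∎

## 4. The norms on the cylinder

From now on $\eta=1/400$, and $w$ is the least multiple of $k$ exceeding $N^{1-\eta}$.

### 4.1. First estimates

Let $u$ be a convex function on $\mathbb Z$, interpolated linearly, and put
$$\gamma_l=u(l+1)-2u(l)+u(l-1).$$
Write $u(\lambda)=\sum u(\lambda_i)$. For multiples $a<b$ of $k$ define
$$
Z(a,b)=\frac1{(b-a)!}\sum_{|\lambda|=|\rho_{(a,b]}|}\big\|V_\lambda|_{\mathcal H_{a,0}}\big\|^2\,e^{u(\lambda)-u(\rho_{(a,b]})},\qquad\lambda=(\lambda_{a+1},\dots,\lambda_b).
$$
Up to normalization, $Z(0,n)$ is the squared norm of $\Psi_n^\sigma$ when the monomials $x^l$ are orthogonal with squared norms $e^{u(l)}$. Constant $\gamma$ corresponds to a cylinder.

We may sum over non-decreasing $\lambda$ only, replacing $(b-a)!$ by the order $\operatorname{aut}\lambda$ of the stabilizer of $\lambda$. For a non-zero term the intermediate energies
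$$E_i=\sum_{a<j\leq i}(\lambda_j-\rho_j)$$
are non-negative. Thus $\lambda$ is majorized by $\rho_{(a,b]}$. In particular its entries lie in $[\rho_{a+1},\rho_b]$, and
$$
u(\rho_{(a,b]})-u(\lambda)=\sum_l\gamma_lP_l,\qquad P_l=\sum_{a<i\leq b}\big((l-\rho_i)_+-(l-\lambda_i)_+\big)\geq0.\tag{4.1}
$$
So $Z(a,b)$ depends only on the $\gamma_l$ with $\rho_{a+1}<l<\rho_b$, and it is non-increasing in each of them.

Let $c$ be a multiple of $k$ between $a$ and $b$. Keeping only the terms with $E_c=0$ gives the product rule
$$
Z(a,b)\geq Z(a,c)\,Z(c,b).\tag{4.2}
$$
Also $V_{\rho_{(0,k]}}e^\mu=\ell!\,(k-\ell)!\,e^{\mu+k\beta}$, and $\operatorname{aut}\rho_{(0,k]}\leq\ell!\,(k-\ell)!$. Hence $Z(a,b)\geq1$, and $Z$ increases with the interval.

Put $R=\|\rho_{(a,b]}\|^2-\|\lambda\|^2=2\sum P_l$. Summation by parts gives
$$
R=\sum_iE_i(\rho_{i+1}-\rho_i+\lambda_{i+1}-\lambda_i),\qquad\sum_i(\lambda_i-\rho_i)^2=\sum_iE_i(\rho_{i+1}-\rho_i-\lambda_{i+1}+\lambda_i).
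$$
Therefore
$$
\sum_{k\mid i}E_i\leq R,\qquad\sum_i(\lambda_i-\rho_i)^2\leq R,\qquad\max_iE_i\leq2R.\tag{4.3}
$$

**Lemma 6.** *Let $b-a\leq AN$ and $\gamma_l\geq1/(AN)$ for all $l$. Then $\log Z(a,b)\leq C(b-a)\log N$. The terms with $R>N^2\log^2N$ contribute at most $\frac12$.*

*Proof.* The sequence $(E_i)$ determines $\lambda$. By (4.1), (4.3) and Lemma 2, the terms with a given $R$ contribute at most $(2+R)^{C(b-a)}e^{-R/(2AN)}$. Sum over $R$. ∎

### 4.2. Cutting the cylinder

For each multiple $c$ of $k$, fix one of the slopes $u'_c$ of $u$ on $[\rho_c,\rho_{c+1}]$. For $E,E'\geq0$ put
$$
\mathcal K(a,b;E,E')=\frac1{(b-a)!}\sum_\lambda\big\|V_\lambda|_{\mathcal H_{a,E}}\big\|^2\,e^{D},\qquad D=u(\lambda)-u(\rho_{(a,b]})+u'_aE-u'_bE' .
$$
The sum is over the $\lambda$ with $|\lambda|=|\rho_{(a,b]}|+E'-E$ whose entries lie in $[\rho_a-N^{1-4\eta},\rho_b+N^{1-4\eta}]$. Adding an affine function to $u$ does not change $D$.

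**Proposition 2.** *Let $b-a\leq AN$ and $E,E'\leq N^{1+2\eta}$. Assume that $\gamma_l\leq A/N$ on $[\rho_{a-w},\rho_{a+w}]$ and on $[\rho_{b-w},\rho_{b+w}]$. Then*
$$
\mathcal K(a,b;E,E')\leq\exp(CN^{1-2\eta})\,Z(a-w,b+w).
$$
*If $E=0$, the assumption near $a$ is not needed and $a-w$ may be replaced by $a$. The same holds at $b$ if $E'=0$.*

*Proof.* By periodicity we may take $a=0$, and we may take $s$ bounded. At each end with non-zero energy, replace $u$ by its linear continuation beyond distance $(q+1)N^{1-4\eta}$ from $[\rho_a,\rho_b]$. This does not change $\mathcal K$. Then drop the restriction on the entries of $\lambda$, and call the larger sum $\tilde{\mathcal K}$.

We treat the end $b$. Normalize $u'_b=0$. Then $u$ is non-decreasing on $[\rho_{b+1},\infty)$, and all its slopes are at most $\epsilon=CN^{-4\eta}$.

Apply Proposition 1 to the image of a unit vector on which $V_\lambda$ attains its norm. This gives
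$$
\|V_\lambda\|^2\leq N^{CS}\sum_{\mathbf w}\|\mathbf wV_\lambda\|^2,\qquad S\leq CN^{(1+2\eta)49/50}.
$$
The sum is over the at most $N^{CS}$ words allowed there. Note that $S\log N=o(N^{1-4\eta})$.

Expand $\mathbf wV_\lambda$ one letter at a time. By (2.2), a letter $Y_j[t]$ appends $j$ entries $\pi$ to the sequence. By (2.3), a letter $B_t$ either lowers one entry by $t$, or passes to the right and lowers $E$ by $t$. The norm of $B_t$ on energies at most $E$ is at most $\sqrt E$.

The expansion has at most $N^{CS}$ terms, indexed independently of $\lambda$. Each has norm at most $N^{CS}\|V_{\lambda'}|_{\mathcal H_{a,E_1}}\|$ with $E_1\leq E$. For each term the map $\lambda\mapsto\lambda'$ is injective, and it lengthens $\lambda$ by some $m\leq kS$ divisible by $k$.

We follow $D$ through these steps, keeping $u'_b=0$.

* Lowering an entry by $t$ decreases $D$ by at most $\epsilon t$.
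* Lowering $E$ does not decrease $D$, because $u'_a\leq0$.
* When $\pi$ is appended, the root sequence gains $j$ entries, all at least $\rho_{b+1}$. Each of them exceeds $|\pi|/j$ by at most $t/j+C$. Since $u(\pi)\geq j\,u(|\pi|/j)$, the quantity $D$ decreases by at most $\epsilon(t_++C)$.

The total decrease is at most $\epsilon(E'+CS)\leq CN^{1-2\eta}$. The factorial changes by a factor at most $N^{CS}$. Thus
$$
\tilde{\mathcal K}(a,b;E,E')\leq\exp(CN^{1-2\eta})\max_{E_1\leq E,\ m\leq kS,\ k\mid m}\tilde{\mathcal K}(a,b+m;E_1,0).
$$

By the reflection symmetry the same argument applies at the end $a$. We arrive at
$$\tilde{\mathcal K}(a-m',b+m;0,0)=Z(a-m',b+m).$$
This sum involves only values of $u$ which we have not changed, and it is at most $Z(a-w,b+w)$. ∎

**Proposition 3.** *Let $a,b,c$ be multiples of $k$ with $b-a\leq AN$ and $a+4w\leq c\leq b-4w$. Assume that $\gamma_l\geq1/(AN)$ for all $l$, and that $\gamma_l\leq A/N$ on $[\rho_{c-4w},\rho_{c+4w}]$. Then*
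$$
0\leq\log Z(a,b)-\log Z(a,c)-\log Z(c,b)\leq CN^{1-\eta}\log N .
$$

*Proof.* The first inequality is (4.2). By Lemma 6, at least half of $Z(a,b)$ comes from non-decreasing $\lambda$ with $R\leq N^2\log^2N$. For each of them, (4.3) provides a multiple $i$ of $k$ in $[c-w,c+w]$ with
$$
E_i+(\lambda_i-\rho_i)^2+(\lambda_{i+1}-\rho_{i+1})^2\leq N^{1+2\eta}.\tag{4.4}
$$
Cut $\lambda$ after the index $i$ into $\lambda'$ and $\lambda''$. By (4.4) their entries satisfy the restriction in the definition of $\mathcal K$. The operator norm is submultiplicative, and $\operatorname{aut}\lambda\geq\operatorname{aut}\lambda'\operatorname{aut}\lambda''$. Hence Proposition 2 gives
$$
Z(a,b)\leq2\sum_i\sum_{E\leq N^{1+2\eta}}\mathcal K(a,i;0,E)\,\mathcal K(i,b;E,0)\leq e^{CN^{1-2\eta}}Z(a,c+2w)\,Z(c-2w,b).
$$

Apply this inequality first to $(a,b)$ at $c-2w$, and then to $(c-4w,b)$ at $c+2w$. The result is
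$$
Z(a,b)\leq e^{CN^{1-2\eta}}Z(a,c)\,Z(c-4w,c+4w)\,Z(c,b).
$$
Lemma 6 bounds the middle factor. ∎

### 4.3. The free energy

For constant $\gamma_l=\gamma$ the number $Z(a,a+n)$ does not depend on $a$ or $s$. We denote it by $Z_n^\ell(\gamma)$.

**Theorem 4.** *Let $\delta=1/2000$. There is a constant $f=f(k,p)$ such that for every $\ell$*
$$
\log Z^\ell_{N_1}(\gamma)=N_1\Big(\frac{p+1}2\log\frac1\gamma+f\Big)+O(N^{1-\delta}),
$$
*uniformly for $k\mid N_1$ and $N_1/N,\ N\gamma\in[A^{-1},A]$.*

*Proof.* Let $\kappa=N^{-\eta/2}$, and let $n$ be the least multiple of $k$ exceeding $\kappa N$.

*Step 1: the sector does not matter.* Let $\ell<\ell'$ and $d=(\ell'-\ell)n/k$. Define $\alpha\in\mathfrak h$ by $(\alpha,\beta_r)=-[\ell<r\leq\ell']$.

Pairing (2.1) with $\Gamma_\alpha(1)e^{\mu+n\beta}$ inserts the factor $\prod_{\ell<\chi_i\leq\ell'}(1-x_i)$ into each term of $\Psi_n^{(\ell,s)}$. So pairing with the degree $d$ part of this vector gives $\pm\Psi_n^{(\ell',s)}$. That part has norm at most $N^C$. Comparing the two root sequences, we get
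$$Z_n^{\ell'}(\gamma)\leq N^Ce^{C\gamma n^2}\mathcal K(0,n;0,d),$$
with $\mathcal K$ taken in the sector $(\ell,s)$. Propositions 2 and 3 and Lemma 6 now give
$$
\log Z_n^{\ell'}(\gamma)\leq\log Z^\ell_{n+4w}(\gamma)+CN^{1-\eta}\leq\log Z_n^\ell(\gamma)+CN^{1-\eta}\log N .
$$
But $\Psi_n^{(k,s)}=\Psi_n^{(0,s+1)}$, so $Z_n^k=Z_n^0$. Hence all the $\log Z_n^\ell(\gamma)$ agree within $O(N^{1-\eta}\log N)$.

Cut the interval $(0,N_1)$ into pieces of length $n$ and one piece of length between $n$ and $2n$. Proposition 3, with Lemma 6 for the last piece, gives
$$
\frac1{N_1}\log Z^\ell_{N_1}(\gamma)=\frac1n\log Z^0_n(\gamma)+O(\kappa\log N).\tag{4.5}
$$

*Step 2: the sphere.* Take $\sigma=(0,0)$ and $M=qN-p-2$. Every term of $\Psi_N^\sigma$ is a product of differences in which each variable occurs $M$ times. So $\Psi_N^\sigma$ is an $SU(2)$-invariant vector in the $N$-th tensor power of the space of polynomials of degree at most $M$.

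The invariant norm corresponds to $e^{u(l)}=\binom Ml^{-1}$, that is, to
$$
\gamma_l=\log\frac{(l+1)(M-l+1)}{l(M-l)}\geq\frac1M\qquad(0<l<M).
$$
Put $\gamma_l=1$ for the other $l$.

The terms of $Z(0,N)$ define a probability distribution on the $\lambda$. By Schur's lemma the one-particle density matrix is scalar. Hence each value $0,\dots,M$ occurs in $\lambda$ on average $N/(M+1)$ times.

On the other hand, $\sum_{i=1}^N(l-\rho_i)_+=l(l+p+2)/(2q)$ when $l\leq M$ is a non-negative multiple of $kq$. The same holds up to $O(1)$ for all $0\leq l\leq M$. For $l/M$ bounded away from $0$ and $1$ we get
$$
\mathbb EP_l=\frac{l(l+p+2)}{2q}-\frac N{M+1}\,\frac{l(l+1)}2+O(1)=\frac{p+1}{2q\gamma_l}+O(1).\tag{4.6}
$$

*Step 3: dependence on $\gamma$.* Put $g(y)=\frac1n\log Z_n^0\big(y/(qN)\big)$, and let $y,y'\in[5,20]$. In the range of (4.6) we have $qN\gamma_l=\frac1{x(1-x)}+O(1/N)$ with $x=l/M$. So there is a multiple $a$ of $k$ such that
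$$y-C\kappa\leq qN\gamma_l\leq y\qquad(\rho_a<l\leq\rho_{a+n}).$$
Replace these $qn$ numbers $\gamma_l$ by $y'/(qN)$, and denote the new sum by $Z'(0,N)$. By (4.2) and monotonicity for $Z$, and by Proposition 3 for $Z'$,
$$
\log Z'(0,N)-\log Z(0,N)\leq n\big(g(y')-g(y)+C\kappa\log N\big).
$$
By (4.1), Jensen's inequality and (4.6), the left side is at least
$$-n\Big(\frac{p+1}2\,\frac{y'-y}y+C\kappa\Big).$$
Hence
$$
g(y')-g(y)\geq-\frac{p+1}2\,\frac{y'-y}y-C\kappa\log N .
$$
Sum this inequality over steps of length about $\sqrt\kappa$, and then exchange $y$ and $y'$. We obtain
$$
g(y')-g(y)=-\frac{p+1}2\log\frac{y'}y+O(\sqrt\kappa\log N).\tag{4.7}
$$

Finally put
$$\phi(\gamma)=\frac1{N_1}\log Z^0_{N_1}(\gamma)+\frac{p+1}2\log\gamma,\qquad N_1=k\lceil1/\gamma\rceil .$$
For small $\gamma$ and $\gamma\leq\gamma'\leq2\gamma$, choose $N$ with $qN\gamma\in[5,10]$. By (4.5) and (4.7),
$$\phi(\gamma')-\phi(\gamma)=O(\gamma^{\eta/4}\log\gamma^{-1}).$$
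Summation over dyadic scales shows that $\phi(\gamma)=f+O(\gamma^\delta)$ for a constant $f$. One more use of (4.5) proves the theorem. ∎

On a cylinder of circumference $L$, in units of the magnetic length, $\gamma=8\pi^2/L^2$. The number $P_l$ is the momentum polarization at the orbital $l$ studied in [ZMP], [PH].

**Corollary 1.** *For $L^2/N$ in a compact subset of $(0,\infty)$,*
$$
\frac1{qN}\sum_l\mathbb EP_l=\frac{p+1}{16\pi^2q}\,L^2\,\big(1+O(N^{-\delta/2})\big).
$$

*Proof.* By (4.1), $\log Z_N^\ell(\gamma)$ is convex in $\gamma$, with derivative $-\sum\mathbb EP_l$. Compare the derivative with the difference quotients of step $\pm\gamma N^{-\delta/2}$. ∎

## 5. The norms on the torus

### 5.1. The Gram matrix

Put
$$
\gamma=\frac{4\pi\tau_2}{N_\phi},\qquad F_N(\tau)=N\Big(\frac{p+1}2\log\frac1\gamma+f\Big).
$$
Let $G(\tau)$ be the Gram matrix of the $\Phi^\sigma$, $\sigma\in\Sigma$. The estimates below are uniform for $\tau_2\in[A^{-1},A]$.

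**Lemma 7.** *For every $\sigma$ we have $\log\langle\Phi^\sigma,\Phi^\sigma\rangle\leq F_N+CN^{1-\delta}$.*

*Proof.* Extend a non-decreasing $\lambda\in\{0,\dots,N_\phi-1\}^N$ by $\lambda_{i+N}=\lambda_i+N_\phi$. If $\Phi_\lambda^\sigma\neq0$, we can shift the indices so that $\sum_{i=1}^N(\lambda_i-\rho_i)=0$. The terms of (2.4) then correspond to the $N$-periodic sequences $E_i\geq0$ with $E_i-E_{i-1}=\lambda_i-\rho_i$. By (2.5), each term may be computed at any index $a$.

The power of $\mathfrak q$ in such a term has modulus $e^{-\gamma R/4}$, where
$$
R=2N_\phi E_a+\|\rho_{(a,a+N]}\|^2-\|\lambda_{(a,a+N]}\|^2 .
$$
The summations by parts of Section 4.1 hold with sums over one period. So (4.3) holds as well.

The terms with a given $R$, for all $\lambda$ together, have total modulus at most $(2+R)^{CN}e^{C\sqrt{1+R}}e^{-\gamma R/4}$. Those with $R>N^2\log^2N$ therefore form a vector of norm at most $1$.

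For each $\lambda$ at most $N^3$ terms remain. Compute each of them at a multiple $a$ of $k$ in $[0,N)$ which satisfies (4.4), and bound the trace by the dimension times the norm. For $u(l)=\gamma l^2/2$ we have $u'_{a+N}-u'_a=\gamma N_\phi$, so the weight $e^{-\gamma R/2}$ equals $e^D$. The Cauchy–Schwarz inequality gives
$$
\langle\Phi^\sigma,\Phi^\sigma\rangle\leq2+\exp(CN^{1/2+\eta})\max_{a,\ E\leq N^{1+2\eta}}\mathcal K(a,a+N;E,E).
$$
Now apply Proposition 2 and Theorem 4. ∎

**Lemma 8.** *The mean of $\log\det G$ over any interval of length $2$ in $\tau_1$ is at least $|\Sigma|F_N-CN^{1-\delta}$.*

*Proof.* Fix $\tau_2$. Put
$$
T(\lambda)=\frac1{2N_\phi}\sum_i\Big(\lambda_i+\frac12-\frac{N_\phi}2\Big)^2,\qquad u(\lambda)=4\pi\tau_2\,T(\lambda).
$$
The exponent in (2.4) equals $E+T(\rho_{(a,a+N]})-T(\lambda)$.

When $a$ increases by one, $T(\rho_{(a,a+N]})$ increases by $\rho_{a+1}+\frac12$. So it has a unique minimum, at the index $a$ with $\rho_a<0\leq\rho_{a+1}$. Call this index $a_\sigma$, and put $\rho^\sigma=\rho_{(a_\sigma,a_\sigma+N]}$. Then for $\lambda\in\{0,\dots,N_\phi-1\}^N$
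$$
\Phi^\sigma_\lambda=\mathfrak q^{\,T(\rho^\sigma)-T(\lambda)}\,c_\lambda^\sigma(\zeta),\qquad\zeta=e^{\pi i\tau},
$$
where $c_\lambda^\sigma$ is holomorphic in the unit disc. The number $c_\lambda^\sigma(0)$ is the matrix element of $V_\lambda$ between the lines $\mathcal H_{a_\sigma,0}$ and $\mathcal H_{a_\sigma+N,0}$.

Let $v^\sigma(\zeta)$ be the vector with coordinates $e^{(u(\lambda)-u(\rho^\sigma))/2}c^\sigma_\lambda(\zeta)$. On the circle $|\zeta|=e^{-\pi\tau_2}$ the Gram determinant of these vectors equals $\det G$. Its logarithm is subharmonic in $\zeta$. So it suffices to bound the determinant from below at $\zeta=0$.

The first $k$ entries of $\rho^\sigma$ determine $\sigma\in\Sigma$. Order $\Sigma$ lexicographically by these entries. Consider the non-decreasing $\lambda$ whose first $k$ entries are those of $\rho^\sigma$. For $\sigma'>\sigma$ we have $c_\lambda^{\sigma'}(0)=0$, because an intermediate energy would be negative. So the distance from $v^\sigma(0)$ to the span of the later vectors is at least the norm of its restriction to these $\lambda$.

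Choose multiples $a',b'$ of $k$ with
$$a_\sigma+k\leq a'<a_\sigma+2k,\qquad a_\sigma+N-k<b'\leq a_\sigma+N .$$
Restrict further to the $\lambda$ which agree with $\rho$ outside $(a',b']$. Since $V_{\rho_{i+1}}$ does not vanish on $\mathcal H_{i,0}$, the squared norm of this restriction is at least $C^{-1}Z(a',b')$.

The Gram determinant is the product of the squared distances. Theorem 4 completes the proof. ∎

The two lemmas combine as follows.

**Theorem 5.** *Let $g_1(\tau)\leq\dots\leq g_{|\Sigma|}(\tau)$ be the eigenvalues of $G(\tau)$. For every $i$ and every interval $I$ of length $2$,*
$$
\int_I\big|\log g_i(\tau)-F_N(\tau)\big|\,d\tau_1\leq CN^{1-\delta}.
$$

*Proof.* By Lemma 7 the functions $F_N+CN^{1-\delta}-\log g_i$ are non-negative. By Lemma 8 the integral of their sum is $O(N^{1-\delta})$. ∎

### 5.2. The Hall viscosity

As a distribution, the right side of (2.7) would have an atom at a zero of $\det\mathcal G_U$. We check that such atoms do not affect the leading order.

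**Lemma 9.** *On each compact set, the total mass of these atoms is bounded independently of $N$ and $U$.*

*Proof.* Consider combinations of the $\Phi^\sigma$ whose coefficients are holomorphic near $\tau_0$ and do not all vanish there. Let $m_N(\tau_0)$ be the largest order of vanishing at $\tau_0$ of such a combination. The atom at $\tau_0$ is at most $2\pi|\Sigma|\,m_N(\tau_0)$.

The coefficient of $x^\lambda$ in
$$
\Theta_N^\sigma(x)=\sum_{a\in\mathbb Z}\operatorname{Tr}\big(V(x_N)\cdots V(x_1)\,\mathfrak q^{L_0}\,\big|\,\mathcal H_a\big)
$$
differs from $\Phi_\lambda^\sigma$ by two powers of $\mathfrak q$, one independent of $\sigma$ and one independent of $\lambda$. So we may compute $m_N$ from the $\Theta_N^\sigma$.

The $a$-th term is homogeneous in $x$ of degree $NQ+qN^2/2$, where $Q$ is the value of $\beta(0)$ on $\mathcal F_a$. Hence a linear relation splits into one relation for each $Q$.

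Divide by the $p$-th power of the Vandermonde determinant of the last $k$ variables, and set these variables equal to $y$. As in Section 2.2, the last $k$ factors become a multiple of $\Gamma_{k\beta}(y)$, which acts on $\mathcal B$ alone. By Wick's theorem, each term of $\Theta_N^\sigma$ becomes the corresponding term of $\Theta^\sigma_{N-k}$, multiplied by $y^{kQ}$ and by a factor common to all $\sigma$ and $a$. At $\tau_0$ this factor is non-zero for generic $x$ and $y$. Thus $m_N\leq m_{N-k}$.

By Lemma 8, for one fixed large $N$ the function $m_N$ is finite and has discrete support. ∎

We can now prove the formula (1.1).

**Theorem 6.** *Let $k\geq1$ and $p\geq0$. For each multiple $N$ of $k$, let $U$ be any non-zero subspace of $\mathbb C^\Sigma$. Then for every smooth compactly supported function $\varphi$ on the upper half-plane,*
$$
\frac1{N\dim U}\int\varphi\ \omega_U=\frac{p+2}4\int\varphi\ \frac{d\tau_1d\tau_2}{\tau_2^2}+O_\varphi(N^{-1/2000}).
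$$
*For every relatively compact domain $\mathcal D$ whose boundary has measure zero,*
$$
\lim_{N\to\infty}\frac1{N\dim U}\int_{\mathcal D}\omega_U=\frac{p+2}4\int_{\mathcal D}\frac{d\tau_1d\tau_2}{\tau_2^2}.
$$

*Proof.* The eigenvalues of the compression of $G$ to $U$ lie between $g_1$ and $g_{|\Sigma|}$. By Theorem 5 and (2.6),
$$
\frac{\log\det\mathcal G_U}{N\dim U}=-\frac{p+2}2\log\tau_2+c_N+O(N^{-\delta})\quad\text{in }L^1_{\rm loc},
$$
where $c_N$ does not depend on $\tau$. Integrate against $\frac12\Delta\varphi$ and use Lemma 9. This gives the first formula. The second follows from the first because $\omega_U\geq0$. ∎

By [ASZ], [R], the Hall viscosity is $\hbar\tau_2^2$ times the curvature per state, divided by the area of the torus. Theorem 6 therefore gives
$$
\eta_H=\tfrac14(p+2)\,\hbar\,\bar n .
$$

**Remark.** The analysis of [R] also concerns terms of order one, which involve the central charge, and the statistics of quasiholes. Our error term does not reach these.
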